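\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\pdeg}{pdeg}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Frac}{Frac}

\title{Klein coverings and rational curves on Fano orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Rational functions with branching orders at least $m_0,m_1,m_2$ in three fibers exist exactly when $1/m_0+1/m_1+1/m_2>1$. They are supplied by Klein's coverings for hypergeometric equations with finite monodromy. Campana conjectured that the corresponding inequality suffices in every dimension: two general points of a smooth Fano orbifold lie on a rational curve that meets each boundary divisor with at least the assigned multiplicity. This paper proves the conjecture, and gives a necessary and sufficient numerical condition for arbitrary smooth orbifolds with finite multiplicities. The curves are lifts of inseparable curves from characteristic $p$. Their branching patterns can be prescribed, which gives analogues of Klein's polynomial identities with any number of terms.
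\end{abstract}

\section{Introduction}

The {\em branching pattern} of a rational function $\PP^1\to\PP^1$ is the list of multiplicities of the points above $0$, $1$ and $\infty$. To prescribe it is to prescribe the multiplicities of the roots in a polynomial identity
\begin{equation}\label{eq:abc}
A_0(x)+A_1(x)+A_2(x)=0.
\end{equation}
Such identities govern pull-back transformations of hypergeometric equations, because branching of order $m$ removes a singularity with the local exponent difference $1/m$; see \cite{V1}. For example, Vidunas \cite[Theorem 5.1, Corollary 5.3]{V2} obtains the Klein coverings of the dihedral equations from identities
\begin{equation}\label{eq:dihedral}
\Theta_1(x)^2-x^{2k+1}\,\Theta_2(x)^2=C\,(1-x)^j\,\Psi(x)^m
\end{equation}
of arbitrarily high degree. If the branching orders in the three fibers are at least $m_0,m_1,m_2\ge2$, the Hurwitz formula forces
\begin{equation}\label{eq:spherical}
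\frac1{m_0}+\frac1{m_1}+\frac1{m_2}>1.
\end{equation}
Conversely, the invariants of the dihedral, tetrahedral, octahedral and icosahedral groups provide a covering whenever (\ref{eq:spherical}) holds \cite{Klein}.

The aim here is to prove this existence statement in all dimensions. Let $X$ be a smooth connected complex projective variety of dimension $n\ge1$, and let $D=\sum D_i$ be a simple normal crossing divisor with irreducible components $D_i$. Assign an integer $m_i\ge2$ to each component, and put
\begin{equation}\label{eq:delta}
\Delta=\sum_i w_iD_i,\qquad w_i=1-\frac1{m_i}.
\end{equation}
The pair $(X,\Delta)$ is called an {\em orbifold}. It is {\em Fano} if $-(K_X+\Delta)$ is ample. For three points on $\PP^1$ this is inequality (\ref{eq:spherical}). Let $f:\PP^1\to X$ be a non-constant map whose image is not contained in $D$. Its {\em branching orders} above $D_i$ are the multiplicities of the points of $f^*D_i$. We call $f$ a {\em Campana curve} if they are all at least $m_i$, for every $i$. The orbifold is {\em rationally connected} if two general points of $X$ lie on a Campana curve. Campana \cite{Ca1} proposed the following statement, which is studied in this form by Chen, Lehmann and Tanimoto \cite{CLT}:
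\begin{quote}
Every Fano orbifold is rationally connected.
\end{quote}
We prove it in Theorem \ref{th:fano}. The curves can be made to pass through any number of general points, with branching orders exactly $m_i$ outside a bounded number of points, where the order is $m_i+1$. More generally, Theorem \ref{th:criterion} characterizes the rationally connected orbifolds by a numerical condition. Subsection \ref{sec:explicit} gives explicit degrees for the identities that extend (\ref{eq:abc})--(\ref{eq:dihedral}) to more terms.

For $\Delta=0$ the statement is the theorem of Campana \cite{Ca0} and Koll\'ar, Miyaoka and Mori \cite{KMM}. It is verified in \cite{CLT} for toric orbifolds. That paper also derives weak approximation for Campana sections over function fields, at places of good reduction, from the existence of suitable Campana curves in the fibers. Related existence theorems are those of Keel and McKernan \cite{KM} for rational curves on surfaces, and of Jovinelly, Lehmann and Riedl \cite{JLR} for curves of higher genus on singular Fano varieties. Campana \cite{Ca2} proved a numerical substitute for the conjecture, called slope rational connectedness. Klein's method is not available in general, since a Fano orbifold may have no non-trivial orbifold covering. Four general lines in $\PP^2$ with multiplicities $2,3,7,41$ are an example.

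Our construction starts from a rational curve that is transversal to $D$. In characteristic $p$, its composition with $x\mapsto x^p$ meets $D$ only with multiplicity $p$. In Section \ref{sec:lift} we lift this composition to characteristic zero, so that each $p$-fold point splits according to a prescribed partition of $p$. The obstruction lies in one cohomology group. Section \ref{sec:patterns} shows that this group vanishes for large $p$ if the starting curve is sufficiently positive, and Section \ref{sec:rc} finds such a curve.

Gaining deformations by composing with Frobenius is Mori's idea \cite{Mori}. The lifting of inseparable three point coverings was developed by Wewers \cite{We}, following Raynaud. Song, Wen and Zhang \cite{SWZ} used characteristic $p$ to prove the conjecture of Edmonds, Kulkarni and Stong \cite{EKS} that every branching pattern of prime degree allowed by the Hurwitz formula occurs. The last two results concern coverings of $\PP^1$, and we do not use them. Our main outside input is the positivity theorem of Campana and P\u{a}un \cite{CP}, recalled in Subsection \ref{sec:subsheaves}.

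\section{Preliminary facts}

The notation $X$, $n$, $D_i$, $m_i$, $w_i$, $\Delta$ is kept throughout. From now on $m$ denotes the least common multiple of the $m_i$, and $m=1$ if $D=0$. Classes of curves are numerical classes.

\subsection{Free rational curves}

A non-constant map $f:\PP^1\to X$ is {\em free} if $f^*T_X$ is globally generated, and {\em very free} if $f^*T_X$ is ample. It is {\em transversal} if $f^*D$ is a reduced divisor. We use the following facts \cite[Sections II.3, IV.3]{Ko}. The free curves form a smooth open subscheme of $\Hom(\PP^1,X)$. If $M$ is an irreducible open subset of it, the evaluation map
\[
\ev:\PP^1\times M\to X
\]
is smooth. Consequently a general member of $M$ avoids any given closed subset of codimension at least 2, and is transversal by generic smoothness. A free curve has non-negative degree on every effective divisor. A rationally connected variety contains very free curves.

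\subsection{Subsheaves of the cotangent bundle}
\label{sec:subsheaves}

Let $B=\sum b_jB_j$ be a $\QQ$-divisor with simple normal crossing support and $0\le b_j\le1$. A saturated subsheaf $\cS\subset\Omega^1_X$ is a subbundle outside a closed set of codimension at least 2. We say that $B_j$ {\em belongs} to $\cS$ if the conormal line of $B_j$ lies in $\cS$ at a general point of $B_j$. If $z$ is a local equation of $B_j$, this means that $\cS$ has a local section of the form
\begin{equation}\label{eq:generator}
dz+z\,\eta,\qquad \eta\in\Omega^1_X.
\end{equation}
We define
\begin{equation}\label{eq:KS}
K(\cS,B)=c_1(\cS)+\sum_{B_j\ \mathrm{belongs\ to}\ \cS}b_jB_j.
\end{equation}
In particular, $K(\Omega^1_X,B)=K_X+B$.

Let $\pi$ be a Kawamata covering of $X$ adapted to $B$. It carries the orbifold cotangent bundle, which contains $\pi^*\Omega^1_X$ and has first Chern class $\pi^*(K_X+B)$. Above a general point of $B_j$ it is generated by $\pi^*\Omega^1_X$ and $z^{-b_j}dz$. Campana and P\u{a}un \cite[Theorem 1.3]{CP} prove the following: {\em if $K_X+B$ is pseudo-effective, then every torsion-free quotient of this bundle has non-negative degree on $\pi^*\alpha$, for every movable class $\alpha$ on $X$.}

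The saturation of $\pi^*\cS$ in this bundle contains $z^{-b_j}$ times the section (\ref{eq:generator}), whenever $B_j$ belongs to $\cS$. Its first Chern class is therefore $\pi^*K(\cS,B)$ plus an effective divisor. Applying the theorem to the quotient by the saturation, we get
\begin{equation}\label{eq:CP}
K(\cS,B)\cdot C\le (K_X+B)\cdot C
\end{equation}
for every free rational curve $C$, provided that $K_X+B$ is pseudo-effective.

\subsection{Parabolic bundles}

For our purposes, a {\em parabolic bundle} is a vector bundle $V$ on $\PP^1$ over an algebraically closed field, with a finite set $Y\subset\PP^1$, subspaces $\ell_y\subset V_y$ of dimension at most 1, and weights $0<w_y<1$ for $y\in Y$. Its degree is
\[
\pdeg V=\deg V+\sum_{y\in Y}w_y\dim\ell_y,
\]
and its slope is the degree divided by the rank. A subbundle $S$ inherits the subspaces $\ell_y\cap S_y$, and a quotient inherits the images of the $\ell_y$. Morphisms must map the marked subspaces into each other. Every parabolic bundle has a unique Harder--Narasimhan filtration. A morphism is zero if all Harder--Narasimhan slopes of its source exceed all those of its target; see \cite{Se}. We call $V$ {\em negative} if $\pdeg S<0$ for every non-zero subbundle $S\subset V$.

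A transversal curve $g:\PP^1\to X$ defines a parabolic bundle $V(g)$. The underlying bundle is $g^*\Omega^1_X$, and $Y=g^{-1}(D)$. If $g(y)\in D_i$, then $\ell_y$ is the conormal line of $D_i$ and $w_y=w_i$. We write $m_y=m_i$ in this case.

\begin{lemma}\label{lm:open}
Consider a family of parabolic bundles with fixed weights over an integral Noetherian scheme $T$. If the geometric generic fiber is negative, then so are all geometric fibers over a dense open subset of $T$.
\end{lemma}

\begin{proof}
A subbundle with $\pdeg S\ge0$ has $\deg S\ge-|Y|$, and the degrees of subbundles are bounded above. So there are finitely many possibilities for its rank, its degree, and the set of $y$ with $\ell_y\subset S_y$. The subbundles with given data form a constructible subset of a Quot scheme of finite type over $T$. The image in $T$ is constructible and misses the generic point.
\end{proof}

\section{Lifts of inseparable curves}
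\label{sec:lift}

In this section $p$ is a prime. For a partition $\lambda=(\lambda_1,\ldots,\lambda_\nu)$ of $p$ we define polynomials $h_j$ in $a_2,\ldots,a_\nu$ by
\begin{equation}\label{eq:hj}
\prod_{i=1}^{\nu}(u-a_i)^{\lambda_i}=u^p+\sum_{j=1}^p h_j(a)\,u^{p-j},\qquad a_1=0.
\end{equation}
The polynomial $h_j$ has integer coefficients and is homogeneous of degree $j$. The following Vandermonde argument is familiar from the study of trees of diameter four \cite{Za}. It is the reason for working with partitions of a prime.

\begin{lemma}\label{lm:vandermonde}
Suppose that $\nu\ge2$. Let $\alpha\ne0$ be a point over a field of characteristic $p$, with $\alpha_1=0$ and $h_1(\alpha)=\ldots=h_{\nu-2}(\alpha)=0$. Then $\alpha_1,\ldots,\alpha_\nu$ are distinct and $h_{\nu-1}(\alpha)\neq0$.
\end{lemma}

\begin{proof}
Put $\pi_j=\sum_i\lambda_i\alpha_i^j$. Then $\pi_0=p=0$, and Newton's identities give $\pi_1=\ldots=\pi_{\nu-2}=0$. Suppose that the $\alpha_i$ take $\nu'$ distinct values. Since $\nu'\ge2$, the sum of the $\lambda_i$ attached to each value lies between $1$ and $p-1$, and is non-zero in the field. By the Vandermonde determinant, $\pi_0,\ldots,\pi_{\nu'-1}$ cannot all vanish. Hence $\nu'=\nu$ and $\pi_{\nu-1}\ne0$. Newton's identities then give $h_{\nu-1}(\alpha)\ne0$.
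\end{proof}

Let $k$ be an algebraically closed field of characteristic $p$, and let $W$ be its ring of Witt vectors. Let $\cX$ be a smooth projective $W$-scheme, with effective Cartier divisors $\cD_i$ and $\cD=\sum\cD_i$. Let $g:\PP^1_k\to\cX_k$ be a map such that $g^*\cD$ is a reduced divisor $Y$, with $\infty\notin Y$. We put
\[
F:\PP^1_k\to\PP^1_k,\quad F(x)=x^p,\qquad\qquad f_0=g\circ F.
\]
For $y\in Y$, let $x_y$ be the point above $y$, and let $z_y$ be a local equation of $\cD$ at $g(y)$. Given integers $0\le e_y\le p$, we define a subsheaf
\begin{equation}\label{eq:E}
E=\big\{\phi\in f_0^*T_{\cX_k}:\ \langle dz_y,\phi\rangle \mbox{ vanishes to order at least $e_y$ at $x_y$, for all $y$}\big\}.
\end{equation}
It does not depend on the choice of $z_y$, since $z_y\circ f_0$ vanishes to order $p$.

\begin{theorem}\label{th:lift}
For each $y\in Y$, let $\lambda_y=(\lambda_{y,1},\ldots,\lambda_{y,\nu_y})$ be a partition of $p$ with $\nu_y\ge2$. Put $e_y=p-\nu_y+2$, and suppose that
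\[
H^1\big(\PP^1_k,E(-r)\big)=0
\]
for some $r\ge0$. Let $t_1,\ldots,t_r\in W$ have distinct reductions $\bar t_j$, different from all $x_y$. Let $P_j\in\cX(W)$ be any lift of $f_0(\bar t_j)$.

Then $f_0$ lifts to a map $f:\PP^1\to\cX$ over the ring of integers of a finite extension of $\Frac W$, such that $f(t_j)=P_j$ for all $j$ and
\begin{equation}\label{eq:pattern}
f^*\cD_i=\sum_{g(y)\in\cD_i}\;\sum_{j=1}^{\nu_y}\lambda_{y,j}\,[b_{y,j}].
\end{equation}
Here the $b_{y,j}$ are distinct finite points of the generic fiber.
\end{theorem}

\begin{proof}
Write $T=f_0^*T_{\cX_k}(-\bar t_1-\ldots-\bar t_r)$. We have an exact sequence
\begin{equation}\label{eq:jets}
0\to E(-r)\to T\to\bigoplus_{y\in Y}k[u]/(u^{e_y})\to0,
\end{equation}
where $u=x-x_y$ in the summand of $y$. Hence $H^1(T)=0$. The $W$-scheme of maps $f:\PP^1\to\cX$ with $f(t_j)=P_j$ is therefore smooth at $f_0$, with relative tangent space $H^0(T)$; see \cite[II.1.7]{Ko}. Its complete local ring $R$ is a power series ring over $W$. Let $\mathfrak m$ be the maximal ideal.

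The pull-back of $\cD$ under the universal map is finite and flat over $R$. It splits into disjoint pieces indexed by $Y$, each of degree $p$. Lift $x_y$ to $W$ and keep the notation $u=x-x_y$. The piece of $y$ is defined by a monic polynomial
\begin{equation}\label{eq:weier}
u^p+\sum_{j=1}^p c_{y,j}\,u^{p-j},\qquad c_{y,j}\in\mathfrak m.
\end{equation}
We have $z_y\circ f_0=u^p\gamma(u^p)$ with $\gamma(0)\ne0$. So a tangent vector $\phi\in H^0(T)$ changes (\ref{eq:weier}) by $\gamma(0)^{-1}\langle dz_y,\phi\rangle$ modulo $u^p$. The coefficients of $1,u,\ldots,u^{e_y-1}$ in (\ref{eq:weier}) are the $c_{y,j}$ with $j\ge\nu_y-1$. By (\ref{eq:jets}) and the vanishing hypothesis, these elements are linearly independent in $\mathfrak m/(\mathfrak m^2+pR)$, taken over all $y$ together. They are thus part of a coordinate system of $R$ over $W$.

Set the other coordinates equal to $0$, and set each $c_{y,\nu_y-1}$ equal to $p$. The resulting quotient of $R$ is the power series ring in the variables $c_{y,j}$ with $j\ge\nu_y$. In it, each $c_{y,j}$ with $1\le j\le\nu_y-1$ becomes a power series $\Phi_{y,j}$ with constant term in $pW$, and $\Phi_{y,\nu_y-1}=p$.

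Now introduce variables $a_{y,2},\ldots,a_{y,\nu_y}$, and let $h_{y,j}$ be the polynomials (\ref{eq:hj}) for the partition $\lambda_y$. Substitute $c_{y,j}=h_{y,j}(a)$ for all $j\ge\nu_y$. The polynomials (\ref{eq:weier}) factor as in (\ref{eq:hj}) precisely when
\begin{equation}\label{eq:system}
h_{y,j}(a)=\Phi_{y,j}\big(\,h_{y',j'}(a):\ y'\in Y,\ j'\ge\nu_{y'}\big),\qquad y\in Y,\quad 1\le j\le\nu_y-1.
\end{equation}
There are as many equations as unknowns. Let $Q$ be the quotient of $W[[a]]$ by these equations. They lie in the maximal ideal, so $\dim Q\ge1$ by Krull's theorem.

Consider a local homomorphism from $Q$ to a complete discrete valuation ring, in which $p=0$ is allowed. With its absolute value, put
\[
\delta_y=\max_j|a_{y,j}|<1,\qquad \delta=\max_y\delta_y^{\nu_y}.
\]
The right-hand sides of (\ref{eq:system}) have absolute value at most $\max(|p|,\delta)$. If $\delta_y>0$, divide the $a_{y,j}$ by one of largest absolute value, and let $\alpha_y\neq0$ be the reduction of the resulting point. By Lemma \ref{lm:vandermonde}, $h_{y,j}(\alpha_y)\ne0$ for some $j\le\nu_y-1$. For that $j$ we have $|h_{y,j}(a)|=\delta_y^j\ge\delta_y^{\nu_y-1}$. Therefore
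\[
\delta_y^{\nu_y-1}\le\max(|p|,\delta)\qquad\mbox{for all }y.
\]
If $\delta>|p|$, then an index $y$ with $\delta=\delta_y^{\nu_y}$ would give $\delta_y^{\nu_y-1}\le\delta_y^{\nu_y}$, which is impossible. So $\delta\le|p|$, and
\begin{equation}\label{eq:estimate}
\delta_y^{\nu_y-1}\le|p|,\qquad |h_{y,j}(a)|\le|p|\quad\mbox{for }1\le j\le\nu_y-1.
\end{equation}

It follows that $\dim Q/pQ=0$. Otherwise $Q/pQ$ would have a quotient domain of dimension 1. Its normalization would be a complete discrete valuation ring with $p=0$ and $a\ne0$, contrary to (\ref{eq:estimate}). Thus $Q$ is finite over $W$, and has a quotient domain of dimension 1 in which $p\ne0$. Its normalization is the ring of integers of a finite extension of $\Frac W$. Over this ring we obtain a lift $f$ satisfying (\ref{eq:pattern}), with $b_{y,j}=x_y+a_{y,j}$.

It remains to see that these points are distinct. Points with different $y$ have different reductions. Since $h_{y,\nu_y-1}(a)=p$, the first inequality in (\ref{eq:estimate}) is an equality. For $j\le\nu_y-2$ we then have $|h_{y,j}(a)|\le|p|<\delta_y^j$, so $h_{y,j}(\alpha_y)=0$. By Lemma \ref{lm:vandermonde} the coordinates of $\alpha_y$ are distinct, and so are the $a_{y,j}$.
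\end{proof}

\section{Prescribed branching patterns}
\label{sec:patterns}

Here we verify the hypothesis of Theorem \ref{th:lift} for large $p$. The next lemma is a parabolic version of the bound of Shepherd-Barron \cite{SB} and Sun on the instability of a Frobenius pull-back.

\begin{lemma}\label{lm:frobenius}
In the setting of $(\ref{eq:E})$, suppose that $\cX_k$ has dimension $n$, and put $s=|Y|$. Give $V=g^*\Omega^1_{\cX_k}$ the lines spanned by the $dz_y$, with weights $w_y\in\frac1m\ZZ$. Suppose that $V$ is negative, and that $e_y\le p\,w_y+c$ for all $y$, where $c\ge0$. Then $E$ is a direct sum of line bundles of degree at least
\[
\frac{p}{mn}-s\,(c+n).
\]
\end{lemma}

\begin{proof}
The dual bundle $E^\vee$ agrees with $F^*V$ away from the $x_y$. Near $x_y$ it is generated by $F^*V$ and $u^{-e_y}F^*\theta_y$, where $\theta_y$ is any local section of $V$ spanning $\ell_y$ at $y$. The bundle $F^*V$ has the canonical connection $\nabla$, for which the sections pulled back from $V$ are horizontal. On $E^\vee$ it has at most simple poles at the $x_y$.

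Let $L\subset E^\vee$ be a line subbundle, with a non-zero rational section $\xi$. Let $\rho$ be the dimension of the span of $\xi,\nabla\xi,\nabla^2\xi,\ldots$ over $k(x)$, the derivatives being taken along $d/dx$. The first $\rho$ of these sections form a basis of the span. The span is stable under $\nabla$, so its reduced echelon basis with respect to a rational frame of $V$ has entries in $k(x^p)$. Hence it is the generic fiber of $F^*S$ for a subbundle $S\subset V$ of rank $\rho$.

Let $S'$ be the saturation of $F^*S$ in $E^\vee$. If $\ell_y\subset S_y$, we can choose $\theta_y$ in $S$. Otherwise $\theta_y$ and a local frame of $S$ are part of a frame of $V$. Therefore
\[
\deg S'=p\deg S+\sum_{\ell_y\subset S_y}e_y\;\le\; p\,\pdeg S+sc\;\le\;-\frac pm+sc.
\]
The Wronskian $\xi\wedge\nabla\xi\wedge\ldots\wedge\nabla^{\rho-1}\xi$ defines a non-zero homomorphism
\[
L^{\otimes\rho}\to\det S'\otimes\Omega^1_{\PP^1}\Big(\sum_y x_y\Big)^{\otimes\rho(\rho-1)/2}.
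\]
Thus $\rho\deg L\le-p/m+sc+\rho(\rho-1)(s-2)/2$. Since $1\le\rho\le n$, we get $\deg L\le-p/(mn)+s(c+n)$. Apply this to the direct summands of $E^\vee$.
\end{proof}

We return to the complex orbifold $(X,\Delta)$.

\begin{theorem}\label{th:patterns}
Let $g:\PP^1\to X$ be a transversal curve such that $V(g)$ is negative. Fix $r\ge1$ and $c\ge0$. Then the following holds for all sufficiently large primes $p$.

For each $y\in g^{-1}(D)$, choose any partition $\lambda_y$ of $p$ with at least $p/m_y-c$ parts. Then $r$ general points of $X$ lie on a rational curve of class $p[g]$ that avoids the intersections of the $D_i$, and whose branching orders above $D_i$ are exactly the parts of the partitions $\lambda_y$ with $g(y)\in D_i$.
\end{theorem}

\begin{proof}
Choose the coordinate on $\PP^1$ so that $g(\infty)\notin D$. Fix finitely many line bundles that span the numerical classes of divisors, one of them ample. These bundles, the variety $X$, the divisors $D_i$, the map $g$ and the points of $g^{-1}(D)$ are defined over a finitely generated subring $\Lambda\subset\CC$. After localizing $\Lambda$ we may assume the following. The ring $\Lambda$ is smooth over $\ZZ$. The model of $X$ is smooth and projective over $\Lambda$, with connected geometric fibers. The divisor $g^*D$ is a disjoint union of sections of the affine line. By Lemma \ref{lm:open}, all geometric fibers of $V(g)$ are negative.

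For each large prime $p$ there is a homomorphism $\Lambda\to k=\overline{\mathbb F}_p$. It lifts to an injective homomorphism $\Lambda\to W$. Indeed, choose \'etale coordinates on $\operatorname{Spec}\Lambda$ over $\ZZ$ at this point. Lift their values to elements of $W$ that are algebraically independent over $\QQ$, which is possible because $pW$ is uncountable. Hensel's lemma gives the lift. It is injective because the domain $\Lambda$ is algebraic over the subring generated by the coordinates. Let $\cX$ be the resulting model over $W$.

If $\lambda_y$ has $\nu_y$ parts, then $\nu_y\ge2$ for large $p$, and $e_y=p-\nu_y+2\le p\,w_y+c+2$. By Lemma \ref{lm:frobenius} we have $H^1(E(-r))=0$ once $p$ exceeds a bound independent of the partitions. So Theorem \ref{th:lift} applies. It gives a curve with the required branching through every tuple $(P_1,\ldots,P_r)$ in a residue polydisc of $\cX^r(W)$. This polydisc is Zariski dense in the generic fiber of $\cX^r$. The curves lift $g\circ F$, so their degrees on the chosen line bundles are $p$ times those of $g$.

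The maps with these degrees and these branching orders are parametrized by a scheme $H$ of finite type over $\Frac\Lambda$. We have shown that the evaluation map $H\times(\PP^1)^r\to X^r$ is dominant after an extension of the ground field. It is therefore dominant over $\Frac\Lambda$, and over $\CC$.
\end{proof}

\section{Rationally connected orbifolds}
\label{sec:rc}

To use Theorem \ref{th:patterns} we need one transversal curve with a negative parabolic bundle. We find it by a Grauert--M\"ulich argument; see \cite{LR} for this method on families of free rational curves. It requires a family with irreducible evaluation fibers, which is provided by Koll\'ar's construction of combs from conjugate curves \cite{Ko2}.

\begin{lemma}\label{lm:comb}
Let $C$ be a free rational curve on $X$. For arbitrarily large integers $N$, there is an irreducible open subset $M\subset\Hom(\PP^1,X)$ of free curves of class $N[C]$ such that the generic fiber of $\ev:\PP^1\times M\to X$ is geometrically irreducible.
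\end{lemma}

\begin{proof}
Put $K=\CC(X)$, and let $\eta\in X(K)$ be the generic point. The deformations of $C$ dominate $X$. So over a finite extension $L$ of $K$ there is a free deformation $\PP^1_L\to X$ of $C$ that sends $0$ to $\eta$. By enlarging $L$ we make $N=[L:K]\ge2$ as large as we wish. Choose a finite closed point of $\PP^1_K$ with residue field $L$, and glue the point $0$ of $\PP^1_L$ to it. Mark the point $\infty\in\PP^1_K$, and contract $\PP^1_K$ to $\eta$. We get a one-pointed stable map of genus 0 and class $N[C]$, defined over $K$. Geometrically it is a comb with $N$ free teeth.

In the stack of such stable maps, let $\cU$ be the open substack where the pull-back of $T_X$, twisted by minus the marked point, has no $H^1$. It contains the comb. By deformation theory, evaluation at the marked point makes $\cU$ smooth over $X$, and the maps with a smooth source are dense in $\cU$. Let $\cU_0$ be the connected component containing the comb. Its generic fiber over $X$ is smooth and irreducible, and has a $K$-point. Hence this fiber is geometrically irreducible.

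The maps in $\cU_0$ with a smooth source form the quotient stack of $\PP^1\times M$ by $\mathrm{PGL}_2$, for a component $M$ of the scheme of free curves. Since $\mathrm{PGL}_2$ is connected, $M$ has the stated property.
\end{proof}

\begin{lemma}\label{lm:GM}
Let $C$ be a free rational curve such that $K(\cS,\Delta)\cdot C<0$ for every non-zero saturated subsheaf $\cS\subset\Omega^1_X$. Then there is a transversal curve $g$, whose class is a positive multiple of $[C]$, such that $V(g)$ is negative.
\end{lemma}

\begin{proof}
Take $M$ as in Lemma \ref{lm:comb}, with $N>mn^2$. Let $g$ be the geometric generic member of $M$, and put $V=V(g)$. By Lemma \ref{lm:open}, applied to a finite covering of an open subset of $M$, it is enough to prove that $V$ is negative.

Let $\mu_1>\ldots>\mu_t$ be the Harder--Narasimhan slopes of $V$, and suppose that $\mu_1\ge0$. Let $j$ be the first index with $\mu_j-\mu_{j+1}>1$, or let $j=t$ if there is none. Let $S$ be the $j$th term of the filtration. Then $\mu_j\ge-(n-1)$, so
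\begin{equation}\label{eq:lower}
\pdeg S>-n^2.
\end{equation}
By uniqueness of the filtration, $S$ is defined over $\CC(M)$. After shrinking $M$, it extends to a subbundle of $\ev^*\Omega^1_X$. We claim that it comes from $X$. This is clear if $S=V$, so assume $j<t$.

Let $\cT$ be the kernel of the differential of $\ev$. Sections of $\ev^*\Omega^1_X$ can be differentiated along $\cT$, with the forms pulled back from $X$ regarded as constant. Differentiating sections of $S$ gives an $\cO$-linear map
\[
\sigma:\cT\to\mathcal Hom(S,\ev^*\Omega^1_X/S).
\]
We restrict it to the generic curve. There $\cT$ is an extension of $T_{\PP^1}$ by the kernel of $H^0(g^*T_X)\otimes\cO\to g^*T_X$. This kernel is a direct sum of copies of $\cO(-1)$. Hence $H^1(\cT)=0$, and $\cT(1)$ is globally generated. Each global section $v$ of $\cT(1)$ gives a homomorphism
\[
\sigma(v):S\to(V/S)(1).
\]

This homomorphism is parabolic. To see this, suppose that $\ell_y\subset S_y$, and let $z$ be a local equation of $D$ at $g(y)$. The point $y$ lies over the generic point of a component of $\ev^{-1}(D)$. At that generic point, $S$ has a section $\ev^*dz+(z\circ\ev)\,\eta$, with $\eta$ a section of $\ev^*\Omega^1_X$. Both $\ev^*dz$ and $z\circ\ev$ are constant along $\cT$, so the derivative of this section vanishes at $y$. Thus $\sigma(v)$ annihilates $\ell_y$.

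Since $\mu_j>\mu_{j+1}+1$, every $\sigma(v)$ is zero. Hence $\sigma=0$. This says that the map defined by $S$ to the Grassmann bundle of $\Omega^1_X$ has zero derivative along the generic fiber of $\ev$. That fiber is geometrically irreducible, and the characteristic is zero. So the map factors through a rational section over $X$, which proves the claim.

Thus $S$ agrees generically with $g^*\cS$ for a saturated subsheaf $\cS\subset\Omega^1_X$. The curve $g$ avoids the locus where $\cS$ is not a subbundle. For each $D_i$ that does not belong to $\cS$, it also avoids the points of $D_i$ where the conormal line lies in $\cS$. Both loci have codimension at least 2. Therefore $S=g^*\cS$, and
\[
\pdeg S=N\;K(\cS,\Delta)\cdot C\le-\frac Nm<-n^2.
\]
This contradicts (\ref{eq:lower}).
\end{proof}

Condition (ii) below is Campana's slope rational connectedness \cite{Ca2}, with the added requirement that the movable class be the class of a rational curve.

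\begin{theorem}\label{th:criterion}
For an orbifold $(X,\Delta)$ the following conditions are equivalent.
\begin{enumerate}
\item[(i)] Two general points of $X$ lie on a Campana curve.
\item[(ii)] There is a free rational curve $C$ on $X$ such that $K(\cS,\Delta)\cdot C<0$ for every non-zero saturated subsheaf $\cS\subset\Omega^1_X$.
\item[(iii)] There is an integer $s$ with the following property. For every $r\ge1$, a general $r$-tuple of points of $X$ lies on a rational curve that avoids the intersections of the $D_i$, and whose branching orders above each $D_i$ are equal to $m_i$, except at no more than $s$ points where the order is $m_i+1$.
\end{enumerate}
The curves in {\rm(iii)} can be chosen with classes proportional to that of any curve $C$ satisfying {\rm(ii)}.
\end{theorem}

\begin{proof}
Assume (ii). Take $g$ from Lemma \ref{lm:GM}, and put $s=D\cdot g$. Given $r$, choose a large prime $p\equiv1\pmod m$. Apply Theorem \ref{th:patterns} with $c=1$ to the partitions
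\[
\lambda_y=(m_y+1,m_y,\ldots,m_y),
\]
which have $(p-1)/m_y$ parts. This proves (iii) and the last assertion. Clearly (iii) implies (i).

Assume (i). The Campana curves form a countable union of constructible subsets of $\Hom(\PP^1,X)$. One of these dominates $X\times X$ by evaluation at $0$ and $\infty$. Fixing a general value at $0$, we get a smooth irreducible variety $T$ and a family $G:\PP^1\times T\to X$ of Campana curves, such that $G(0,\cdot)$ is a constant point outside $D$ and $G(\infty,\cdot)$ is dominant. After shrinking $T$, the map $G(\infty,\cdot)$ is smooth, and the reduced divisor $Z=G^{-1}(D)$ is \'etale over $T$. All members of the family are then free. Let $C$ be one of them.

Let $\cS$ be a saturated subsheaf of rank $\rho\ge1$. Let $I$ be the set of $i$ such that $D_i$ belongs to $\cS$, and put $D_I=\sum_{i\in I}D_i$. The inclusion of $\cS$ defines a non-zero section $\theta$ of $\Omega^\rho_X\otimes(\det\cS)^{-1}$. Formula (\ref{eq:generator}) shows that $\theta$ is a section of
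\[
\Omega^\rho_X(\log D_I)(-D_I)\otimes(\det\cS)^{-1}
\]
in codimension 1, and hence everywhere. Choose a general $t\in T$, and put $f=G(\cdot,t)$. Choose tangent vectors $v_1,\ldots,v_\rho$ to $T$ at $t$ such that the section
\[
\tau=(G^*\theta)(v_1,\ldots,v_\rho)\in H^0\big(\PP^1,f^*(\det\cS)^{-1}\big)
\]
does not vanish at $\infty$. It vanishes at $0$, since $G(0,\cdot)$ is constant.

Consider a point of $f^{-1}(D_I)$, and let $c_i\ge0$ be its multiplicity in $f^*D_i$. Logarithmic forms pull back to forms with at most a simple pole along $Z$. So the order of $\tau$ at this point is at least
\[
\sum_{i\in I}c_i-1\;\ge\;\sum_{i\in I}w_ic_i.
\]
The inequality holds because $c_i\ge m_i$ for some $i\in I$. Adding the zeros of $\tau$, we find
\[
-c_1(\cS)\cdot C\ge1+\sum_{i\in I}w_i\,D_i\cdot C.
\]
This is (ii).
\end{proof}

\begin{theorem}\label{th:fano}
Every Fano orbifold is rationally connected. More generally, the conditions of Theorem $\ref{th:criterion}$ hold in each of the following cases, and {\rm(ii)} holds for every very free curve $C$.
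\begin{enumerate}
\item[(a)] The divisor $-(K_X+\Delta)$ is nef and big.
\item[(b)] The variety $X$ is rationally connected, and there is an effective $\QQ$-divisor $B$ such that $(X,B)$ is log canonical, $-(K_X+B)$ is nef, and the coefficient of each $D_i$ in $B$ is greater than $w_i$.
\end{enumerate}
\end{theorem}

\begin{proof}
We first reduce (a) to (b). The pair $(X,\Delta)$ is klt, so $X$ is rationally connected by Zhang's theorem on klt pairs with nef and big anticanonical divisor \cite{Zh}. Write $-(K_X+\Delta)\sim_\QQ A+A'$ with $A$ ample and $A'$ effective. For rational numbers $0<\varepsilon'\ll\varepsilon\ll1$, put $B=\Delta+\varepsilon A'+\varepsilon'D$. Then $(X,B)$ is klt and $-(K_X+B)$ is ample.

Assume (b). Let $w_i'>w_i$ be the coefficient of $D_i$ in $B$, and put $\Delta'=\sum w_i'D_i$. Let $C$ be a very free curve, and let $\cS\ne0$ be a saturated subsheaf of $\Omega^1_X$. On a general deformation of $C$, the sheaf $\cS$ restricts to a subbundle of a sum of line bundles of negative degree. Hence
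\begin{equation}\label{eq:weight0}
c_1(\cS)\cdot C<0.
\end{equation}

Let $\mu:\widetilde X\to X$ be a log resolution of $(X,B)$, and let $\widetilde\cS\subset\Omega^1_{\widetilde X}$ be the saturated subsheaf with the same generic fiber as $\cS$. A general deformation of $C$ lifts to a free curve $\widetilde C$ that misses the exceptional divisors. Fix an ample divisor $A$ and a rational number $\varepsilon>0$. For a sufficiently large and divisible $N$, choose a general member $H$ of the very ample system $|N(\varepsilon A-K_X-B)|$. Let $\widetilde B$ be the sum of the strict transform of $B$, the reduced exceptional divisor, and $\frac1N\mu^*H$. It has simple normal crossing support and coefficients in $[0,1]$.

Since $(X,B)$ is log canonical, $K_{\widetilde X}+\widetilde B$ is $\QQ$-linearly equivalent to $\varepsilon\mu^*A$ plus an effective exceptional divisor. So (\ref{eq:CP}) applies, and gives
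\[
K(\cS,\Delta')\cdot C\;\le\; K(\widetilde\cS,\widetilde B)\cdot\widetilde C\;\le\;\varepsilon\,A\cdot C.
\]
Letting $\varepsilon\to0$ we get $K(\cS,\Delta')\cdot C\le0$. Choose $0<\kappa<1$ with $w_i\le\kappa w_i'$ for all $i$. By (\ref{eq:KS}) and (\ref{eq:weight0}),
\[
K(\cS,\Delta)\cdot C\;\le\;\kappa\,K(\cS,\Delta')\cdot C+(1-\kappa)\,c_1(\cS)\cdot C\;<\;0.\qedhere
\]
\end{proof}

\begin{remark}
Case (b) applies with $B=D$ whenever $X$ is rationally connected and $-(K_X+D)$ is nef. The multiplicities $m_i$ are then arbitrary. This includes a smooth toric variety with its toric boundary, the case treated in \cite{CLT}.
\end{remark}

\begin{remark}\label{rm:picard}
Condition (ii) for $\cS=\Omega^1_X$ reads $(K_X+\Delta)\cdot C<0$. Hence, if $X$ has Picard number 1, the orbifold is rationally connected if and only if it is Fano.
\end{remark}

\subsection{Explicit cases}
\label{sec:explicit}

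Let $X=\PP^n$ be the hyperplane $z_0+\ldots+z_{n+1}=0$ in $\PP^{n+1}$, with the divisors $D_i=\{z_i=0\}$. A rational curve on $X$ is a polynomial identity
\begin{equation}\label{eq:fermat}
A_0(x)+A_1(x)+\ldots+A_{n+1}(x)=0.
\end{equation}
By Remark \ref{rm:picard}, the orbifold is rationally connected exactly when
\[
\frac1{m_0}+\frac1{m_1}+\ldots+\frac1{m_{n+1}}>1,
\]
in agreement with (\ref{eq:spherical}). In this case we can start from a line, and all bounds become explicit.

\begin{theorem}\label{th:explicit}
Let $p$ be a prime and $r\ge1$. Let $\lambda_0,\ldots,\lambda_{n+1}$ be partitions of $p$, where $\lambda_i$ has $\nu_i\ge r+1$ parts, and suppose that
\begin{equation}\label{eq:count}
\nu_0+\ldots+\nu_{n+1}\ge p+2+(n+1)(r+1).
\end{equation}
Then there is an identity $(\ref{eq:fermat})$ with pairwise coprime polynomials $A_i\in\CC[x]$ of degree $p$, such that the multiplicities of the roots of $A_i$ are the parts of $\lambda_i$. The corresponding curve can be chosen through $r$ general points of $\PP^n$.
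\end{theorem}

\begin{proof}
Over $k=\overline{\mathbb F}_p$, choose distinct $y_i$ and non-zero $\gamma_i$ with $\sum\gamma_i=\sum\gamma_iy_i=0$. Let $g$ be the line $z_i=\gamma_i(x-y_i)$. Then $f_0$ is given by $z_i=\gamma_i(x-x_i)^p$, where $x_i^p=y_i$. Put $e_i=p-\nu_i+2$, and let $E'$ be the kernel of the surjection
\[
\bigoplus_i\cO(p-e_i)\to\cO(p),\qquad (q_i)\mapsto\sum_i(x-x_i)^{e_i}q_i.
\]
Varying each $z_i$ by $(x-x_i)^{e_i}q_i$ defines a generically surjective map $E'\to E$. So $H^1(E(-r))=0$ will follow from $H^1(E'(-r))=0$.

Put $d=p-r<p$. We have $d-e_i\ge-1$, so it is enough to show that the polynomials $(x-x_i)^j$ with $e_i\le j\le d$ span all polynomials of degree at most $d$. This is the classical apolarity argument. Let $\psi$ be a linear form that annihilates them. The polynomial $\psi\big((x-t)^d\big)$ in $t$ has degree at most $d$, and vanishes at $t=x_i$ to order at least $d-e_i+1=\nu_i-r-1$. By (\ref{eq:count}) these orders add up to more than $d$. So the polynomial is zero. The binomial coefficients $\binom dj$ are non-zero in $k$, and hence $\psi=0$.

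Theorem \ref{th:lift} now applies. All the data are defined over $\QQ$, and we pass to $\CC$ as in the proof of Theorem \ref{th:patterns}.
\end{proof}

For $n=1$, the sharp existence theorem is that of \cite{SWZ}. For any $n$, the choice $r=n+1$ ensures that (\ref{eq:fermat}) is the only linear relation among the $A_i$.

Take $n=2$, $r=3$ and the multiplicities $2,3,7,41$, whose reciprocals add up to $1+1/1722$. For the prime $p=32719=19\cdot1722+1$, the four partitions $(m_i+1,m_i,\ldots,m_i)$ have $p+18$ parts in total, while (\ref{eq:count}) requires $p+14$. We obtain a four-term counterpart of (\ref{eq:dihedral}),
\begin{equation}
(x-b_0)\,\Theta_0^2+(x-b_1)\,\Theta_1^3+(x-b_2)\,\Theta_2^7+(x-b_3)\,\Theta_3^{41}=0.
\end{equation}
Here the $\Theta_i$ are pairwise coprime square-free polynomials with $\Theta_i(b_i)=0$. Each term has degree $32719$, and any three terms are linearly independent.

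\begin{remark}
The curves of Theorem \ref{th:criterion} remove singularities in the same way as Klein's coverings. Consider a linear differential system on $X\setminus D$ whose local monodromy around $D_i$ has order dividing $m_i$. Its pull-back along any curve in (iii) has non-trivial local monodromy at no more than $s$ points, however high the degree of the curve.
\end{remark}

\begin{remark}
Campana \cite{Ca1} also considers a stricter notion, in which every branching order above $D_i$ must be divisible by $m_i$, and he allows $m_i=\infty$. We do not prove those versions. The parts of a partition of a large prime cannot all be divisible by $m_i$, so our construction leaves one exceptional branching order for each point where the starting curve meets $D$.
\end{remark}

\end{document}
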